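# Rational maps with conformally equivalent Siegel disk boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a conformal map between boundary arcs of two Siegel disks or Herman rings of rational maps is algebraic. Its graph lies on a curve invariant under a pair of iterates, so these iterates are factors of a single rational map. Nothing is assumed about the degrees, the periods, the rotation numbers or the critical orbits, and the conformal map is not assumed to respect the dynamics or the Julia sets. In particular, a boundary arc of a polynomial Siegel disk determines the polynomial, among those of its degree, up to a bounded number of choices.

## 1. Introduction

The Siegel disks of different rational maps often look alike. If the rotation number is of bounded type, the boundary is a quasicircle [Zh1]. McMullen [Mc] showed that quadratic-like maps with the same rotation number of bounded type are $C^{1+\alpha}$-conformally conjugate along the boundaries of their Siegel disks. He also showed that these boundaries are asymptotically self-similar when the rotation number is a quadratic irrational. Similar results hold for Herman rings [FH]. In degree three, Zakeri [Za] for fixed disks and Fu, Hu and Muzician [FHM] for $2$-cycles found whole curves of polynomials with the same rotation number and with both critical points on the Siegel boundaries. This raises the question of how much of a map is remembered by such a boundary.

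For Julia sets the corresponding question was studied by Levin [Le], Levin and Przytycki [LP], Dujardin, Favre and Gauthier [DFG], and Ji and Xie [JX]. The last two papers show, under hypotheses on measures or on expansion, that a local conformal isomorphism between Julia sets is algebraic. They require the whole Julia set to be preserved locally, and they use expansion on it. The boundary of a rotation domain is only a part of the Julia set. When it is a Jordan curve, it carries an irrational rotation and contains no periodic point. We show that it is nevertheless just as rigid.

Let $f$ and $g$ be rational maps of degree at least two. Let $\Delta$ and $\Delta'$ be rotation domains (Siegel disks or Herman rings) of $f$ and $g$. Passing to iterates, we assume that both are fixed. An *angle coordinate* of $\Delta$ is a $1$-periodic holomorphic map $\Phi$ on a strip $\{0<\operatorname{Im}t<Y\}$, $Y\le\infty$, which induces a conformal isomorphism from the quotient cylinder onto $\Delta$ (minus its center, for a disk). It satisfies
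$$f\circ\Phi(t)=\Phi(t+\theta),\qquad \theta\in\mathbb R\setminus\mathbb Q .$$
The real axis corresponds to one boundary component. The two components of a Herman ring have angles $\theta$ and $-\theta$. We write $\Psi$ and $\theta'$ for the same objects attached to $\Delta'$. If $\mathcal D$ is a disk centered on $\mathbb R$, then $\mathcal D^+$ is its upper half.

**Definition.** A univalent map $h$ on a domain $U\subset\widehat{\mathbb C}$ is a *boundary isomorphism* from $\Delta$ to $\Delta'$ if, for some $\Phi$ and some disk $\mathcal D$, however small, the set $V=\Phi(\mathcal D^+)$ satisfies
$$\overline V\subset U,\qquad h(V)\subset\Delta',\qquad h(\overline V\cap\partial\Delta)\subset\partial\Delta' .$$

**Main Theorem.** *Let $h:U\to\widehat{\mathbb C}$ be a boundary isomorphism from $\Delta$ to $\Delta'$. Then*

*(a) $h\circ\Phi(t)=\Psi(at+b)$ near an interval of $\mathbb R$, for an angle coordinate $\Psi$, a rational $a>0$ and a real $b$;*

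*(b) there are $m,n\ge1$ and non-constant rational maps $F,\pi_1,\pi_2$ such that*
$$f^m\circ\pi_1=\pi_1\circ F,\qquad g^n\circ\pi_2=\pi_2\circ F,$$
*and $h$ is a branch of the algebraic function $\pi_2\circ\pi_1^{-1}$;*

*(c) $(\deg f)^m=(\deg g)^n$, $\ n\theta'-am\theta\in\mathbb Z$, and $h(U\cap J(f))=h(U)\cap J(g)$.*

For Jordan boundaries the hypothesis becomes much simpler.

**Corollary 1.1.** *Let $X\subset\partial\Delta$ and $X'\subset\partial\Delta'$ be boundary components which are Jordan curves. Every univalent map sending a subarc of $X$ into $X'$ is a boundary isomorphism, and is therefore algebraic.*

**Corollary 1.2.** *If $X$ is as above, the only univalent germ which fixes a point of $X$ and maps $X$ locally into itself is the identity. There is no boundary isomorphism from one boundary component of a Herman ring to the other.*

So McMullen's self-similarity is never exact, and his conjugacies extend conformally across an arc only when the maps are algebraically related.

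**Corollary 1.3.** *Let $\Delta$ be a Siegel disk, of any period, of a polynomial of degree $d$. Up to affine conjugacy, at most $C(d)$ polynomials of degree $d$ have a Siegel disk admitting a boundary isomorphism from $\Delta$. In particular, in the bounded type cubic families of [Za] and [FHM], any arc of a Siegel boundary determines the conjugacy class of the polynomial up to $C(3)$ choices.*

**Remark 1.4.** Siegel boundaries are Jordan curves for bounded type rotation numbers [Zh1], and for polynomials with almost every rotation number [Zh2]. The preprint [BT] treats all quadratic polynomials. The Douady–Sullivan conjecture predicts that they always are. The Main Theorem does not use this property. However, if a boundary were not locally connected, $\overline V$ could be large, and we make no claim about germs defined only near one of its points.

The global nature of the maps is essential in (b). A locally defined map can share its Siegel disk with uncountably many commuting maps [Ch].

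Section 2 contains two estimates for the Schwarzian derivative of $\Phi$. The idea of summing Schwarzian errors against area comes from Graczyk and Świątek [GS]. In Section 3 we prove that $h$ is affine in angle coordinates, using commutators close to the identity as in [Gh]. Section 4 passes from the local to the global statement. It starts from the continuation method of Buff and Epstein [BE] and Inou [In], which needs a local conjugacy as input. Our main task is to produce one.

## 2. Angle coordinates and their Schwarzian derivatives

In this section we set up the notation and prove the estimates used in Section 3. Standard facts from complex dynamics can be found in [Mi].

### 2.1. Symmetries

**Lemma 2.1.** *$\Phi$ does not extend meromorphically across any real point.*

*Proof.* Suppose that it extends to a disk $\mathcal D$. The formula $\Phi(t+n\theta)=f^n\circ\Phi(t)$ and periodicity extend it to a strip around $\mathbb R$. The same formula then shows that $\{f^n\}$ is normal near $\Phi(\mathbb R)\subset\partial\Delta\subset J(f)$, which is impossible. ∎

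Let $h$ be a boundary isomorphism. Then $h\circ\Phi(t)$ tends to $\partial\Delta'$ as $\operatorname{Im}t\to0$. After shrinking $\mathcal D$, we can therefore write
$$h\circ\Phi=\Psi\circ H\quad\text{on }\mathcal D^+,$$
with $\operatorname{Im}H\to0$ as $\operatorname{Im}t\to0$. By reflection and a further shrinking, $H$ is univalent near $\overline{\mathcal D}$, and real and increasing on $\mathbb R$.

We conjugate $f$ and $g$ so that $\infty\in\Delta$ and $\infty\in\Delta'$. Fix $y_0<1/4$ such that $\Phi$ and $\Psi$ are bounded on $\{0<\operatorname{Im}t<2y_0\}$. In Sections 2 and 3, all disks $\mathcal D,\mathcal D_0,\dots$ are centered on $\mathbb R$, and are so small that only points with $\operatorname{Im}t\le y_0$ occur.

A *symmetry* on a disk $\mathcal D_0$ is a map $\Gamma$, univalent near $\overline{\mathcal D_0}$ and real and increasing on $\mathbb R$, such that
$$\Phi\circ\Gamma=\gamma\circ\Phi\quad\text{on }\mathcal D_0^+$$
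for some $\gamma$ holomorphic on a connected neighborhood of $\overline{\Phi(\mathcal D_0^+)}$. We do not require $\gamma$ to be injective. A composition of symmetries is a symmetry where it is defined.

Put $T_\tau(t)=t+\tau$ and $\widetilde T_{\tau'}=H^{-1}\circ T_{\tau'}\circ H$. The sets
$$\Lambda=\{n\theta+k: n\ge1,\ k\in\mathbb Z\},\qquad \Lambda'=\{n\theta'+k: n\ge1,\ k\in\mathbb Z\}$$
are dense in $\mathbb R$. For $\tau\in\Lambda$, the map $T_\tau$ is a symmetry, with $\gamma=f^n$. For $\mathcal D_0\Subset\mathcal D$ and small $\tau'\in\Lambda'$, the map $\widetilde T_{\tau'}$ is a symmetry on $\mathcal D_0$, with $\gamma=h^{-1}\circ g^n\circ h$.

### 2.2. Two estimates

Let $S$ denote the Schwarzian derivative, and put
$$\rho(t)=\operatorname{Im}t\cdot|\Phi'(t)|,\qquad \sigma_\Phi(t)=(\operatorname{Im}t)^2\,S\Phi(t).$$
Since $\Phi$ is univalent on the disk $D(t,\operatorname{Im}t)$, Kraus's inequality gives $|\sigma_\Phi|\le6$. Given a finite non-empty set $E\subset\mathbb C$, define the *weight*
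$$w(t)=\operatorname{Im}t+\sum_{e\in E}\frac{\rho(t)^2}{\rho(t)^2+|\Phi(t)-e|^2}.$$
By Koebe's theorems, $\rho$ and $w$ change by bounded factors when $t$ moves a bounded hyperbolic distance in the upper half-plane $\mathbb H$. Hence $\rho(t)\ge C^{-1}(\operatorname{Im}t)^B$ for some $B$. Moreover $\rho(t)^2\le C\operatorname{area}\Phi(\{0<\operatorname{Im}<2\operatorname{Im}t\})$, so $\rho(t)\to0$ uniformly as $\operatorname{Im}t\to0$.

For $0<c\le 1/2$, a set $\mathcal T$ is *$c$-separated* if the disks $D(t,c\operatorname{Im}t)$, $t\in\mathcal T$, are pairwise disjoint modulo $\mathbb Z$.

**Lemma 2.2.** *If $\mathcal T\subset\{r\le\operatorname{Im}t\le y_0\}$ is $c$-separated, then $\sum_{t\in\mathcal T}w(t)\le C\log(1/r)$, where $C$ depends only on $c$, $\Phi$ and $E$.*

*Proof.* The disks $D_t=D(\Phi(t),c\rho(t)/4)$ are disjoint and lie in a fixed bounded set. For $z\in D_t$ we have $|z-e|^2+r^{2B}\le C(\rho(t)^2+|\Phi(t)-e|^2)$. Therefore
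$$\sum_t\frac{\rho(t)^2}{\rho(t)^2+|\Phi(t)-e|^2}\le C\int_{\bigcup D_t}\frac{dA(z)}{|z-e|^2+r^{2B}}\le C\log\frac1r .$$
The sum of the terms $\operatorname{Im}t$ is bounded in the same way, by integrating $1/\operatorname{Im}$ over the disks $D(t,c\operatorname{Im}t)$. ∎

**Lemma 2.3.** *Let $\Gamma$ be a symmetry on $\mathcal D_0$, and let $E$ contain the critical points of $\gamma$ in $\overline{\Phi(\mathcal D_0^+)}$. Then*
$$|\sigma_\Phi(\Gamma(t))-\sigma_\Phi(t)|\le Cw(t),\qquad t\in\mathcal D_0^+ .$$
*The same bound holds for $|\sigma_\Psi(H(t))-\sigma_\Phi(t)|$ on $\mathcal D^+$. If $E$ contains the finite critical points of $f$, it also holds for $|\sigma_\Phi(t+\theta)-\sigma_\Phi(t)|$ on $\{0<\operatorname{Im}t\le y_0\}$.*

*Proof.* The chain rule gives
$$(S\Phi\circ\Gamma)\,\Gamma'^2+S\Gamma=(S\gamma\circ\Phi)\,\Phi'^2+S\Phi .$$
Multiply by $y^2$, where $y=\operatorname{Im}t$. We have $y\Gamma'(t)/\operatorname{Im}\Gamma(t)=1+O(y)$ and $|S\gamma(z)|\le C\sum_{e}|z-e|^{-2}$. So the difference is at most $Cy+C\sum_e\rho^2/|\Phi-e|^2$. It is also at most $12$. Together these give the claim. The other two cases are identical. ∎

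## 3. Boundary isomorphisms are affine in angle coordinates

In this section we show that $H$ is affine. If it were not, some symmetry would have an attracting fixed point. We first show that the blow-ups of $S\Phi$ at such a point are not invariant under any real translation. We then use commutators to show that one of them is.

### 3.1. Blow-ups at an attracting fixed point

**Lemma 3.1.** *Let $\Gamma$ be a symmetry with a real fixed point $x_0$ such that $\kappa=\Gamma'(x_0)<1$. For $u\in\mathbb H$ put*
$$P_{n,k}(u)=\kappa^{2k}\,S\Phi(x_0+n\theta+\kappa^ku).$$
*There is $n_0$ with the following properties.*

*(a) For each $n\ge n_0$, $P_{n,k}-P_{n_0,k}\to0$ locally uniformly as $k\to\infty$.*

*(b) No subsequential limit of the normal family $(P_{n_0,k})_k$ has a non-zero real period.*

*Proof.* Let $\chi(u)=x_0+u+O(u^2)$ satisfy $\Gamma\circ\chi(u)=\chi(\kappa u)$. Put $\varphi_n(u)=\Phi(\chi(u)+n\theta)$. Then $\varphi_n=f^n\circ\varphi_0$ and $\varphi_0(\kappa u)=\gamma(\varphi_0(u))$.

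Since $\rho\to0$, every accumulation point of the curve $\varphi_0(\mathrm iy)$, $y\to0$, is fixed by $\gamma$. The accumulation set is connected and $\gamma\ne\mathrm{id}$, so it is a single point $p\in\partial\Delta$. By Koebe's theorem, $\varphi_0(u)\to p$ as $u\to0$ non-tangentially.

The orbit of $p$ lies in $J(f)$, so it visits each critical point at most once. Choose $n_0$ such that $f^n(p)$ is not critical for any $n\ge n_0$. Then $f^{n-n_0}$ is univalent near $f^{n_0}(p)$, and (a) follows from the chain rule and $\rho\to0$.

Let $d$ be the local degree of $f^{n_0}$ at $p$, and put $\mu=\gamma'(p)$ and $\varphi=\varphi_{n_0}$. With $z=\varphi_0(u)$ and $u\to0$ non-tangentially,
$$\frac{\kappa\varphi'(\kappa u)}{\varphi'(u)}=\frac{(f^{n_0})'(\gamma(z))\,\gamma'(z)}{(f^{n_0})'(z)}\longrightarrow\mu^d. \tag{3.1}$$
Since $|u\varphi'(u)|\to0$, this gives $|\mu|\le1$.

Let $P$ be a subsequential limit of $P_{n_0,k}$. Along a further subsequence, the maps
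$$\frac{\varphi(\kappa^ku)-\varphi(\mathrm i\kappa^k)}{\kappa^k\varphi'(\mathrm i\kappa^k)}$$
converge to a univalent map $\varphi_\infty$ on $\mathbb H$ with $S\varphi_\infty=P$. By (3.1), $\varphi_\infty(\kappa u)=\mu^d\varphi_\infty(u)+\mathrm{const}$. Hence $\mu\neq0$ and $\kappa^2P(\kappa u)=P(u)$.

Suppose that $P$ has a real period $c\neq0$. Then all $\kappa^jc$ are periods, so $P$ is constant, and thus $P=0$. So $\varphi_\infty$ is a Möbius map conjugating $u\mapsto\kappa u$ to an affine map with derivative $\mu^d$. As $|\mu|\le1$, it follows that $\mu^d=\kappa$ and that $\varphi_\infty$ is affine.

Now $0<|\mu|<1$. Let $L$ be a Koenigs coordinate of $\gamma$ at $p$. On a small sector at $0$, the function $\ell=L\circ\varphi_0$ satisfies $\ell(\kappa u)=\mu\ell(u)$. We have
$$f^{n_0}\circ L^{-1}(\zeta)=f^{n_0}(p)+c_0\zeta^d(1+O(\zeta)),\qquad c_0\ne0,$$
so $\varphi_\infty$ is an affine function of $\ell^d$. Thus $\ell^d$ is affine, and by homogeneity $\ell(u)^d=\alpha u$. Hence $\varphi_0(u)=L^{-1}((\alpha u)^{1/d})$ on the sector, and so on a small half-disk. The right side extends across small positive $u$. This contradicts Lemma 2.1. ∎

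### 3.2. Short words close to the identity

**Lemma 3.2.** *Suppose that $H$ is not affine. For each $A\ge1$ there are a word $Q$ in the letters $T_\tau^{\pm1}$, $\widetilde T_{\tau'}^{\pm1}$, integers $A_1,A_2\ge0$ with $A_1+A_2=A$, and a holomorphic function $\xi\not\equiv0$ on $\mathcal D$, real on $\mathbb R$, such that*
$$Q(t)=t+\tau^{A_1}\tau'^{A_2}\big(\xi(t)+O(|\tau|+|\tau'|)\big)$$
*locally uniformly on $\mathcal D$ as $(\tau,\tau')\to0$.*

*Proof.* For $A=1$ take $Q=T_\tau$. Suppose that $Q$ and $\xi$ have been found for $A$. The two letters are the flows of the vector fields $\partial_t$ and $\partial_t/H'$. If $\xi\partial_t$ commuted with both fields, then $\xi$ and $H'$ would be constant. So one of them, say $\mathcal X$, has a non-zero bracket with $\xi\partial_t$.

Write $Q=\mathrm{id}+\varepsilon\eta$, where $\varepsilon=\tau^{A_1}\tau'^{A_2}$ and $\eta$ is holomorphic in $(t,\tau,\tau')$. Regard $\varepsilon$ as an independent variable. The commutator of $Q$ with the time-$s$ map of $\mathcal X$ is holomorphic in $(\varepsilon,s)$, and is the identity when $\varepsilon s=0$. Hence it equals $\mathrm{id}+\varepsilon s(\pm[\eta\partial_t,\mathcal X]+O(|\varepsilon|+|s|))$. Taking $s=\tau$ or $s=\tau'$ gives the word for $A+1$. ∎

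### 3.3. Transport along a binary tree

**Proposition 3.3.** *The map $H$ is affine.*

*Proof.* Suppose that it is not. We obtain a contradiction in four steps.

**Step 1.** We construct two contracting symmetries.

Take a real $x\in\mathcal D$ with $H''(x)\ne0$. For small $\tau'\in\Lambda'$ of a suitable sign,
$$\widetilde T_{\tau'}'(x)=H'(x)/H'(\widetilde T_{\tau'}(x))<1 .$$
Composing with a suitable $T_\tau$, $\tau\in\Lambda$, gives a symmetry with a real attracting fixed point near $x$. A high iterate $\Gamma$ of it is a symmetry on a small disk $\mathcal D_0\Subset\mathcal D$, on which
$$0<\kappa_0\le\operatorname{Re}\Gamma'\le|\Gamma'|\le1/5$$
for some $\kappa_0$. Put $s=\log2/\log(1/\kappa_0)$. Fix $A>1/s$, and take $Q$ and $\xi$ from Lemma 3.2.

Choose a disk $\mathcal D_1\Subset\mathcal D_0$ with $\xi\neq0$ on $\overline{\mathcal D_1}$. Choose $\tau_1,\tau_2\in\Lambda$ such that the symmetries $\Gamma_i=T_{\tau_i}\circ\Gamma$ map $\overline{\mathcal D_1}$ into $\mathcal D_1$ with disjoint images. Let $x_0$ be the fixed point of $\Gamma_1$. Let $\kappa\le1/5$, $P_{n,k}$ and $n_0$ be as in Lemma 3.1. Choose $E$ so that Lemma 2.3 applies to $\Gamma_1$, $\Gamma_2$ and $T_\theta$. Define a weight for $\Psi$ in the same way, using the critical points of $g$.

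For $\omega\in\{1,2\}^j$ put $\Gamma_\omega=\Gamma_{\omega_j}\circ\dots\circ\Gamma_{\omega_1}$. These maps are univalent on $\mathcal D_1$, and for fixed $j$ their images are disjoint. Summing geometric series gives, uniformly in $\omega$,
$$|\Gamma_\omega''/\Gamma_\omega'|\le C,\qquad \operatorname{Im}\Gamma_\omega(t)\asymp|\Gamma_\omega'(t)|\operatorname{Im}t. \tag{3.2}$$
Also $\kappa_0\operatorname{Im}t\le\operatorname{Im}\Gamma_i(t)\le\operatorname{Im}t/5$.

We now choose large integers $R$, $K$ and $N$, in this order. All constants below are independent of them.

**Step 2.** We find a point whose descendants have small weight.

Choose $R$ distinct points of $\mathcal D_1$ which are congruent modulo $1$ to points $x_0+n\theta$ with $n\ge n_0$. Let $\mathcal T$ be the set of the $RK$ points $x+\mathrm i\kappa^k$, where $x$ is one of these points and $K\le k<2K$. For large $K$ it is $\frac12$-separated.

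By (3.2), for each $j$ the points $\Gamma_\omega(t)$, with $t\in\mathcal T$ and $|\omega|=j$, form a $c$-separated set with a uniform $c$. Their heights are at least $\kappa^{2K}\kappa_0^j$. By Lemma 2.2 their total weight is at most $C(K+j)$.

Multiply by $2^{-j}$, sum over $j\ge0$, and divide by $RK$. We obtain a point $t_0=x+\mathrm i\kappa^k\in\mathcal T$ such that
$$\mathbb E\sum_{j\ge0}w(t_j)\le \frac CR,\qquad t_j=\Gamma_{\omega_1\dots\omega_j}(t_0). \tag{3.3}$$
Here $\mathbb E$ is the expectation over independent uniform choices of $\omega_1,\omega_2,\ldots\in\{1,2\}$.

**Step 3.** We find a descendant at which $Q$ hardly changes $\sigma_\Phi$.

By Dirichlet's theorem there are $\tau\equiv q\theta$ and $\tau'\equiv q'\theta'$ modulo $1$, with $1\le q,q'\le N$ and $0<|\tau|,|\tau'|\le1/N$. Use these values in $Q$, and put
$$\delta=|\tau^{A_1}\tau'^{A_2}|\le N^{-A}.$$
Up to integer translations, the passage from $t$ to $Q(t)$ consists of at most $CN$ moves of the form $T_{\pm\theta}$, $T_{\pm\theta'}$ or $H^{\pm1}$. Let $w_N(t)$ be the sum of the weights of all points visited. Here we use the weight of $\Psi$ between a move $H$ and the next move $H^{-1}$. By Lemma 2.3,
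$$|\sigma_\Phi(Q(t))-\sigma_\Phi(t)|\le Cw_N(t). \tag{3.4}$$

Each visited point is the image of $t$ under boundedly many real translations and maps $H^{\pm1}$. Such compositions have uniformly bounded distortion. So $w_N$ changes by a bounded factor when $t$ moves a bounded hyperbolic distance. By Lemma 2.2, the sum of $w_N$ over a $c$-separated subset of $\mathcal D_1$ with heights in $[\kappa_0\delta,\delta]$ is at most $CN\log(1/\delta)$.

Take $N>\kappa^{-k}$. Let $\nu=\nu(\omega)$ be the first index with $\operatorname{Im}t_\nu\le\delta$. Then $\operatorname{Im}t_\nu\ge\kappa_0\delta$. Moreover $\kappa_0^\nu\kappa^k\le\delta$, so $2^{-\nu}\le(\delta/\kappa^k)^s$. Summing over the possible values of $\nu$, we get
$$\mathbb E\,w_N(t_\nu)\le C\Big(\frac{\delta}{\kappa^k}\Big)^sN\log\frac1\delta\le C\kappa^{-ks}\,\delta^{s-1/A}\log\frac1\delta .$$
This tends to $0$ as $N\to\infty$. Together with (3.3), it gives $N$ and $\omega$ such that
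$$\sum_{j\ge0}w(t_j)+w_N(t_\nu)\le C/R. \tag{3.5}$$

**Step 4.** We produce a periodic blow-up.

Put $G=\Gamma_{\omega_1\dots\omega_\nu}$. By (3.2), $G'=(1+O(\kappa^k))G'(x)$ at distance $O(\kappa^k)$ from $x$, and $\kappa^kG'(x)\asymp\delta$. Let $|u-\mathrm i|\le1/2$ and $v=x+\kappa^ku$. By Lemma 3.2 we have $Q(G(v))=G(v')$, where
$$v'=x+\kappa^k\big(u+c_R+O(\kappa^k)\big),\qquad c_R=\frac{\tau^{A_1}\tau'^{A_2}\,\xi(G(x))}{\kappa^kG'(x)} .$$
The number $c_R$ is real and independent of $u$, and $C^{-1}\le|c_R|\le C$.

The images of $v$ and $v'$ under $\Gamma_{\omega_1\dots\omega_j}$ lie at bounded hyperbolic distance from $t_j$. Follow the path $v\to G(v)\to Q(G(v))=G(v')\to v'$. Lemma 2.3, (3.4) and (3.5) give
$$|\sigma_\Phi(v)-\sigma_\Phi(v')|\le C/R .$$
Now $\sigma_\Phi(x+\kappa^ku)=(\operatorname{Im}u)^2P_{n,k}(u)$, where $n$ is one of the $R$ integers chosen in Step 2. By Lemma 3.1(a), if $K$ is large enough, replacing $n$ by $n_0$ causes an error of at most $1/R$.

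Let $R\to\infty$ along a subsequence for which $c_R\to c\ne0$ and $P_{n_0,k}\to P$. Then $P(u+c)=P(u)$ for $|u-\mathrm i|\le1/2$, and hence on $\mathbb H$. This contradicts Lemma 3.1(b). ∎

**Remark 3.4.** Apart from Lemma 2.1, this proof uses only that $f$ and $g$ are holomorphic near the closures of the domains. So it applies equally to bounded Siegel disks of entire functions.

## 4. Proof of the Main Theorem

We now know that $H(t)=at+b$ with $a>0$. This is not yet a conjugacy. The angles $a\theta$ and $\theta'$ might be unrelated, or $h$ might conjugate $f$ to an inverse branch of $g$. After a lemma on semiconjugacies, we deal with these two difficulties in Subsections 4.2 and 4.3. The last two subsections complete the proofs.

### 4.1. Semiconjugacies from Riemann surfaces

The following lemma adapts an argument from [BE] and [In]; see also [JX, §2].

**Lemma 4.1.** *Let $F$ be a holomorphic self-map of a connected Riemann surface $Z$, with fibers of bounded cardinality and with a relatively compact orbit. Let $\pi:Z\to\widehat{\mathbb C}$ be holomorphic and non-constant, with $\pi\circ F=f^m\circ\pi$ for some $m\ge1$ and $\pi(Z)\cap J(f)\ne\emptyset$. Then one of the following holds.*

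*(i) $Z$ is the sphere minus at most two points, and $F$ and $\pi$ extend to rational maps. In this case $\deg F=\deg f^m$ and $J(F)=\pi^{-1}(J(f))$.*

*(ii) $Z=\mathbb C$ and $F$ is an expanding affine map. In this case only the fixed point has a relatively compact orbit.*

*Proof.* The iterates of $F$ do not form a relatively compact family of self-maps of $Z$, for otherwise $\{f^{mj}\}$ would be normal on $\pi(Z)$. So $Z$ is not hyperbolic. It is not a torus, since then $J(f)$ would be the whole sphere. Thus $Z$ is $\widehat{\mathbb C}$, $\mathbb C$ or $\mathbb C^*$, and $F$ is rational because its fibers are finite.

If $Z=\widehat{\mathbb C}$, then (i) holds. If $Z\ne\widehat{\mathbb C}$ and $\deg F=1$, the first sentence of the proof leaves only (ii).

In the remaining case each puncture is a superattracting fixed point of $F^2$. Let $z\in Z$ be close to a puncture. The Böttcher coordinate provides points $z_j\to z$, $z_j\ne z$, with $F^{2j}(z_j)=F^{2j}(z)$. If $\pi(z)\in\Delta$, the injectivity of $f$ on $\Delta$ gives $\pi(z_j)=\pi(z)$ for large $j$, which is impossible. So $\pi$ omits $\Delta$ near the puncture, and extends meromorphically to it. ∎

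Let $\mathcal Z$ be the space of germs of irreducible analytic curves in $\widehat{\mathbb C}^2$ on which neither coordinate is constant. Local parametrizations make $\mathcal Z$ a Hausdorff complex manifold of dimension one. Its components are the maximal analytic continuations of the germs. The two coordinates define holomorphic maps $\pi_1,\pi_2:\mathcal Z\to\widehat{\mathbb C}$. A pair $(f^m,g^n)$ acts holomorphically on $\mathcal Z$, with fibers of cardinality at most $\deg f^m\cdot\deg g^n$.

### 4.2. Commensurability of the rotation numbers

We use Levin's theorem [Le], in the form recalled in [JX]:

*Suppose that $J(f)$ is neither the sphere nor contained in a circle. Let $\gamma_j\to\mathrm{id}$ be univalent maps on a domain $O$ meeting $J(f)$, with $\gamma_j^{-1}(J(f))=J(f)\cap O$. Then $\gamma_j=\mathrm{id}$ for all large $j$.*

Our map $f$ satisfies the hypothesis, by Lemma 2.1 and the reflection principle.

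**Lemma 4.2.** *If a translation $T_s$ is a symmetry on some disk, then $s\in\mathbb Q+\mathbb Q\theta$.*

*Proof.* **Step 1.** We show that $\Phi(t+s)$ is an algebraic function of $\Phi(t)$.

Let $Z$ be the component of $\mathcal Z$ containing the germs of $t\mapsto(\Phi(t),\Phi(t+s))$. The map $(f,f)$ sends the germ at $t$ to the germ at $t+\theta$. So it preserves $Z$ and has infinitely many relatively compact orbits there. The surface $Z$ also contains the germs of the graph of $\gamma$, so both of its projections meet $J(f)$. By Lemma 4.1 both projections are rational, as required.

It follows that for each $j\ge1$ the points $(\Phi(t),\Phi(t+js))$ lie on an irreducible algebraic curve $C_j$ which is invariant under $(f,f)$. By Lemma 4.1 its normalization is a sphere, on which $(f,f)$ induces a rational map $F_j$ of degree $\deg f$.

**Step 2.** We compare the curves $C_j$.

The number of non-repelling cycles of $F_j$ is at most $2\deg f-2$. Hence there is $p$, independent of $j$, such that $F_j^p$ has a repelling fixed point. Its projections are repelling fixed points $z_1,z_2$ of $f^p$, with multipliers $\mu_1,\mu_2$.

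Fix a Poincaré function $L_z:\mathbb C\to\widehat{\mathbb C}$ for each repelling fixed point $z$ of $f^p$. In linearizing coordinates the two projections are monomials. So $C_j$ contains a curve
$$\zeta\mapsto\big(L_{z_1}(\zeta^{e_1}),\,L_{z_2}(c_j\zeta^{e_2})\big),\qquad c_j\in\mathbb C^*.$$
We may take $e_1,e_2$ coprime, and they are then determined by $e_1/e_2=\log|\mu_1|/\log|\mu_2|$. Thus the data $z_1,z_2,e_1,e_2$ are the same for infinitely many $j$.

On each $C_j$, one coordinate lies in $J(f)$ exactly when the other does. So for two such indices, $c_j/c_{j'}$ belongs to the group $\mathcal M$ of those $c\in\mathbb C^*$ which preserve $L_{z_2}^{-1}(J(f))$ under multiplication. This group contains $\mu_2$, and it is discrete by Levin's theorem. Therefore $\mathcal M/\langle\mu_2\rangle$ is finite. Hence there are $j_0$ and infinitely many $j$ such that
$$(\mathrm{id},f^{l})(C_j)=(\mathrm{id},f^{l'})(C_{j_0})$$
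for some $l,l'\ge0$ depending on $j$.

Over a suitable small disk in $\Delta$, the curve $C_{j_0}$ is the union of the graphs of finitely many functions. For each of the above $j$, one of these functions, $\beta$, satisfies $f^l(\Phi(t+js))=f^{l'}(\beta(\Phi(t)))$. Two different indices $j,j'$ share the same $\beta$. Then $\Phi(t+js+l_1\theta)=\Phi(t+j's+l_2\theta)$ for some integers $l_1,l_2$. Hence $(j-j')s\in\mathbb Z+\mathbb Z\theta$. ∎

The maps $\widetilde T_{\tau'}=T_{\tau'/a}$ are symmetries for all small $\tau'\in\Lambda'$, and these $\tau'$ span $\mathbb Q+\mathbb Q\theta'$. Lemma 4.2 and a comparison of dimensions give
$$a(\mathbb Q+\mathbb Q\theta)=\mathbb Q+\mathbb Q\theta'. \tag{4.1}$$

### 4.3. The surface of grand orbits

Relation (4.1) does not distinguish forward from backward iterates. We therefore pass to a space on which $g$ acts trivially. Put $\hat g=(\mathrm{id},g)$, and let $\mathcal W$ be the quotient of $\mathcal Z$ by the grand orbits of $\hat g$. Since $\pi_1\circ\hat g=\pi_1$, the map $\pi_1$ descends to $\mathcal W$.

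**Lemma 4.3.** *$\mathcal W$ is a Hausdorff complex manifold of dimension one, and $\pi_1$ and the quotient map are holomorphic. The pair $(f^m,\mathrm{id})$ induces a holomorphic self-map of $\mathcal W$ with fibers of bounded cardinality.*

*Proof.* The quotient map is open. In a given grand orbit, choose a germ $z$ at which the local degree $e$ of $\pi_1$ is least. Then every $\hat g^j$ is locally injective at $z$. Take a disk $O$ around $z$ which $\pi_1$ maps onto a round disk, with a coordinate $\zeta$ in which $\pi_1$ becomes $\zeta^e$.

Suppose that two distinct points of $O$ are equivalent. They have the form $\zeta_0$ and $\eta\zeta_0$, with $\zeta_0\neq0$ and $\eta^e=1\ne\eta$. We have $\hat g^j(\zeta_0)=\hat g^{j'}(\eta\zeta_0)$ for some $j,j'$, and $\pi_1$ is locally injective at this point. So $\hat g^j(\zeta)=\hat g^{j'}(\eta\zeta)$ near $\zeta_0$, and hence on $O$. Iterating gives $\hat g^{je}=\hat g^{j'e}$ on $O$. Since $\pi_2$ is not constant, $j=j'$. This contradicts the local injectivity of $\hat g^j$ at $z$.

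Thus the disks $O$ embed in $\mathcal W$, and we use them as charts. The transition maps are holomorphic because they respect $\pi_1$. Suppose that two such disks lie over the same round disk and contain equivalent points. Continuation along a radius shows that their centers are equivalent. So $\mathcal W$ is Hausdorff.

The map $(f^m,\mathrm{id})$ commutes with $\hat g$, so it descends continuously to $\mathcal W$. It is holomorphic there because $\pi_1$ semiconjugates it to $f^m$. Finitely many classes with a common image have representatives with a common image in $\mathcal Z$. So the fibers have at most $\deg f^m$ points. ∎

### 4.4. Algebraicity

*Proof of the Main Theorem.* **Step 1.** We show that the graph of $h$ lies on a sphere in $\mathcal W$.

By (4.1) there is $m_0\ge1$ such that $am_0$ and $am_0\theta$ belong to $\mathbb Z+\mathbb Z\theta'$. Let $F_0$ be the map induced on $\mathcal W$ by $(f^{m_0},\mathrm{id})$. For small $\operatorname{Im}t>0$, let $\iota(t)\in\mathcal W$ be the class of the germ at $t$ of the curve $(\Phi(t),\Psi(at+b))$. Changing $b$ by an element of $\mathbb Z+\mathbb Z\theta'$ does not change this class. Hence
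$$\iota(t+m_0)=\iota(t),\qquad F_0(\iota(t))=\iota(t+m_0\theta).$$
So the component $W$ containing these classes is invariant, and $F_0$ has infinitely many relatively compact orbits in it.

For $x\in U$, let $[h_x]\in W$ be the class of the germ of the graph of $h$ at $x$. The map $x\mapsto[h_x]$ is a holomorphic section of $\pi_1$, and $U$ meets $J(f)$. By Lemma 4.1, $W$ is a sphere with at most two punctures, and $F_0$ is rational. Consequently the set
$$\mathcal R=\{x\in U:[h_x]\text{ is a repelling periodic point of }F_0\}$$
is dense in $U\cap J(f)$. In particular it has no isolated points.

**Step 2.** We obtain local conjugacies.

Each $x\in\mathcal R$ is a repelling fixed point of some $f^M$, and there are $i,j\ge0$ such that
$$g^i\circ h=g^j\circ h\circ f^M\quad\text{near }x. \tag{4.2}$$
Suppose that $i\le j$. Put $y=g^i(h(x))$, and let $e$ be the local degree of $g^i\circ h$ at $x$. Then (4.2) gives
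$$g^{j-i}(y)=y,\qquad (g^{j-i})'(y)\cdot\big((f^M)'(x)\big)^e=1 .$$
So $j>i$, and $y$ is an attracting periodic point. The points whose orbits land on attracting cycles of $g$ form a discrete set. Since $\mathcal R$ has no isolated points, $i>j$ for infinitely many $x\in\mathcal R$.

Take two such points $x\ne x'$. Increasing $i$ and $j$ together, we may assume that $j$ is the same for both. Let $Z$ be the component of $\mathcal Z$ containing the germs of the graph of $g^j\circ h$. By (4.2), it is invariant under two commuting maps $(f^M,g^{i-j})$ and $(f^{M'},g^{i'-j})$. They fix the germs at $x$ and at $x'$ respectively.

Two commuting expanding affine maps have the same fixed point. So Lemma 4.1(i) holds for one of these two maps, which we write as $(f^M,g^N)$ with $M,N\ge1$. It holds for both projections. Thus the graph of $g^j\circ h$ lies on an irreducible algebraic curve $C'$ invariant under $(f^M,g^N)$. In particular $h$ is algebraic.

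**Step 3.** We show that the graph of $h$ itself lies on an invariant curve.

Let $\mathcal B$ be the set of $\beta\in\mathbb R/\mathbb Z$ such that $(\Phi(t),\Psi(at+\beta))\in C'$ for all $t$ with small $\operatorname{Im}t>0$. It contains $b+j\theta'$. It is finite, because $C'$ meets each vertical line in a finite set.

Replacing $t$ by $t+1$ shows that $\mathcal B$ is invariant under translation by $a$. Applying $(f^M,g^N)$ shows that it is invariant under translation by $N\theta'-aM\theta$. So both numbers are rational, which proves (a).

Choose a multiple $(m,n)$ of $(M,N)$ with $n\theta'-am\theta\in\mathbb Z$. Then $(f^m,g^n)$ maps the curve $(\Phi(t),\Psi(at+b))$ into itself. Hence it preserves the irreducible algebraic curve containing the graph of $h$. Lemma 4.1, applied to the two projections of the normalization of this curve, gives (b) and (c). ∎

### 4.5. Proofs of the corollaries

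Suppose that $g=f$. Then $m=n$ by (c), and so $\theta'-a\theta\in\mathbb Q$. This is impossible if $\theta'=-\theta$, which proves the statement about Herman rings in Corollary 1.2. If $\theta'=\theta$, it gives $a=1$. We record this case:

(∗) *A boundary isomorphism from a boundary component to itself is a translation in the angle coordinate.*

*Proof of Corollary 1.1.* By Carathéodory's theorem, $\Phi$ and $\Psi$ extend to homeomorphisms from $\mathbb R/\mathbb Z$ onto $X$ and $X'$. If $h$ maps the side of the arc facing $\Delta$ to the side facing $\Delta'$, then it is a boundary isomorphism. Suppose instead that it exchanges the sides. Let $H=\Psi^{-1}\circ h\circ\Phi$, a homeomorphism between real intervals.

For small $\tau'=n\theta'+k\in\Lambda'$, the holomorphic map $\gamma=h^{-1}\circ g^n\circ h$ sends a fixed subarc of $X$ into $X$ and preserves its orientation. Away from its finitely many critical points on this arc, $\gamma$ is therefore locally a boundary isomorphism. By (∗) and continuity, $H^{-1}\circ T_{\tau'}\circ H$ is a translation. As $\tau'$ can be arbitrarily small, $H$ is affine. By Lemma 4.2 its slope $a$ satisfies (4.1).

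Hence we can choose $\tau'\to0$ in $\Lambda'$ with $\tau'/a\equiv l\theta$ modulo $1$, where $l\in\mathbb Z$ and $|l|\to\infty$. On the arc we have $\gamma=f^l$ if $l>0$, and $f^{|l|}\circ\gamma=\mathrm{id}$ if $l<0$. These identities persist on a one-sided neighborhood $\Omega=h^{-1}(\Psi(\mathcal D_0^+))$ of a subarc, and $\gamma\to\mathrm{id}$ locally uniformly on $\Omega$. So $f^{|l|}\to\mathrm{id}$ there, and $\Omega$ lies in the Fatou set.

But $\Omega$ lies on the side of $X$ opposite to $\Delta$. Thus $J(f)$ coincides with $X$ near some point. This is impossible, since periodic points are dense in $J(f)$ and $X$ contains none. ∎

*Proof of Corollary 1.2.* Only the first statement remains. By Corollary 1.1 and (∗), such a germ is a translation in the angle coordinate. It fixes a point of $X$, so it is the identity. ∎

*Proof of Corollary 1.3.* Two polynomials are *intertwined* if some pair of their iterates preserves an algebraic curve on which neither coordinate is constant. Favre and Gauthier [FG, Theorem 22 of the arXiv version] proved that a polynomial of degree $d$ is intertwined with at most $C(d)$ conjugacy classes of polynomials of degree $d$. So the first statement follows from part (b) of the Main Theorem. The second follows from [Zh1] and Corollary 1.1. ∎
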